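# Outerplanar graphs have straight-line grid drawings of linear area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex outerplanar graph has a planar straight-line drawing on an $O(\sqrt n)\times O(\sqrt n)$ integer grid. There is no degree restriction, and any given outerplanar embedding can be preserved. In particular, every ordered tree has an order-preserving straight-line drawing of area $O(n)$. These bounds are optimal up to a constant factor.

## 1. Introduction

A *grid drawing* places the vertices of a graph at points of $\mathbb Z^2$. Its *area* is the number of grid points in its bounding box. Determining the area needed for planar straight-line drawings of outerplanar graphs, and even of trees, is a long-standing problem [1, 4, 7]. No superlinear lower bound was known. To our knowledge, the best previous upper bounds are the following.

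| Class and drawing style | Area | Source |
|---|---|---|
| Outerplanar graphs, straight-line | $O(n2^{\sqrt{2\log n}}\sqrt{\log n})$ | Frati, Patrignani, Roselli [9] |
| The same, with maximum degree $d$ | $O(dn\log n)$ | Frati [8] |
| Outerplanar graphs, bends allowed | $O(n\log n)$ | Biedl [2] |
| Trees, straight-line | $n2^{O(\sqrt{\log\log n\log\log\log n})}$ | Chan [4] |
| Trees, straight-line, order-preserving | $O(n\log n)$ | Garg, Rusu [10] |
| Binary trees, straight-line, order-preserving | $n2^{O(\log^* n)}$ | Chan [4] |

Linear area was known for special classes, including unordered binary trees [11] and balanced outerplanar graphs [6]. We improve every bound in the table to $O(n)$.

A *convex body* is a compact convex subset of the plane with nonempty interior. For a linear form $\xi$, let $\operatorname{wid}_\xi(K)$ be the length of the interval $\xi(K)$. A form is *primitive* if its coefficients are coprime integers. The *lattice width* of $K$ is the minimum of $\operatorname{wid}_\xi(K)$ over primitive $\xi$.

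**Theorem 1.** For every $\gamma>0$ there is a constant $C_\gamma$ with the following property. Let $K$ be a convex body with area at least $C_\gamma n$ and lattice width at least $C_\gamma n^\gamma$. Then every $n$-vertex graph with a given outerplanar embedding has an embedding-preserving planar straight-line drawing with all vertices in $K\cap\mathbb Z^2$.

The lattice width of an axis-parallel rectangle is the length of its shorter side. Taking $K$ to be a square gives:

**Corollary 2.** Every $n$-vertex outerplanar graph, and every $n$-vertex ordered tree, has an embedding-preserving planar straight-line drawing on an $O(\sqrt n)\times O(\sqrt n)$ grid. The worst-case area for both classes is $\Theta(n)$.

### Method

One step of our construction resembles the *twisting* idea of Chan and Huang [5] for LR drawings of binary trees. If a path is drawn straight, the widths of the subtrees on its two sides add up. They avoid this by bending the path at recursively chosen nodes, which form a "ruler pattern". They analyse the result with a concave potential $n^p$.

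We twist paths in the dual tree of an outerplanar graph, and we work in arbitrary convex regions instead of boxes. At each separator the path is folded back to its starting point, so the subgraphs on both sides receive long sectors of the region. Each folded stretch is later split and folded again. The turns are made by a light sub-stretch, routed through a thin corridor. One level of the recursion then wastes only a polynomially small fraction of the area, and a concave term $n^{1-\beta}$ in the potential pays for this waste.

We borrow three ideas:

- cutting by rays from a vertex, from point-set embeddings of outerplanar graphs [3, 12];
- using the lattice points of narrow sectors through an affine normalisation, from Chan [4];
- separator recursions with sublinear overhead, from [11, 15, 16].

## 2. Facts about convex bodies

We use four standard facts about a planar convex body $K$.

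**(F1)** Let $I$ be an interval of length $\lambda\operatorname{wid}_\xi(K)$. Then $K\cap\xi^{-1}(I)$ has area at most $2\lambda\operatorname{area}(K)$. If $I\subseteq\xi(K)$, it has area at least $\lambda^2\operatorname{area}(K)$.

The upper bound holds because the cross-section length is concave. The lower bound holds because the set contains a copy of $K$ scaled by $\lambda$.

**(F2)** (John [14].) There is a Euclidean metric on the plane in which $K$ contains a disk of radius 1 and lies in the concentric disk of radius 2.

**(F3)** (Hurkens [13].) If the lattice width of $K$ exceeds $1+2/\sqrt3$, then $K$ has a lattice point in its interior. We use only that lattice width at least 3 suffices.

**(F4)** The points of $K$ within distance $d$ of $\partial K$ have area at most $d$ times the perimeter of $K$. In particular, the inradius is at least the area divided by the perimeter.

## 3. The inductive statement

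Fix an integer $k\ge64$ with $16/k\le\gamma$, and put $\beta=1/k^2$. Let $C$ be sufficiently large in terms of $k$. For $x\ge1$ define

$$t(x)=(Cx)^\beta,\qquad L(x)=\lceil t(x)^k\rceil,\qquad s(x)=t(x)^{16k}=(Cx)^{16/k},$$

$$F(x)=C\,(2x-x^{1-\beta}).$$

Then $Cx\le F(x)\le2Cx$, and $F(x)/x$ is increasing.

### Pieces

A *polygon* is a maximal outerplane graph with at least three vertices, viewed as an oriented disk made of triangles. Its *size* $|G|$ is its number of triangles. A *piece* is a polygon with one or two distinguished boundary edges, called *terminals*. Their endpoints are the *terminal vertices*.

Consider a piece with two terminals $e,f$. Its *spine* is the path in the dual tree from the triangle containing $e$ to the triangle containing $f$. Going from $e$ to $f$, we enter each spine triangle through one side and leave through another. The common vertex of these two sides is the triangle's *pivot*. The third side is either a boundary edge or the terminal of a one-terminal piece *hanging* from the triangle.

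A *block* is a maximal run of consecutive spine triangles with the same pivot, together with everything hanging from them. If there are $b$ blocks, then there are distinct vertices $c_0,\dots,c_{b+1}$ such that block $i$ has pivot $c_i$ and terminals $c_{i-1}c_i$ and $c_ic_{i+1}$. In particular, $e$ and $f$ are disjoint when $b\ge2$.

A piece $G$ is *admissible* if it is one of the following:

- a piece with one terminal;
- a *fan*, which has two terminals, one block, and at least two spine triangles;
- a *long piece*, which has two terminals and at least $L(|G|)^2$ blocks.

### Frames

Direct the boundary of each piece counterclockwise. A *frame* for a piece $G$ is a convex body $K$ together with an injective placement of the terminal vertices at lattice points. We require that each terminal is a segment of $\partial K$ with $K$ on its left, and that two terminals meet only in a shared vertex, if they have one.

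A *drawing in the frame* is an injective map of the disk $G$ into $K$ such that:

- it is affine and orientation-preserving on each triangle;
- it sends vertices to lattice points and extends the given placement;
- it sends every point not on a terminal into $\operatorname{int}K$.

For a form $\xi$, let $S_\xi(a)$ be the set of points $x$ with $|\xi(x)-\xi(v)|\le a$ for some terminal vertex $v$. This is a union of at most four slabs. The frame is *roomy* if

$$\operatorname{area}\bigl(K\setminus S_\xi(s(|G|))\bigr)\ge F(|G|)\qquad\text{for every primitive }\xi.$$

**Proposition 3.** Every admissible piece has a drawing in every roomy frame.

*Proof of Theorem 1 from Proposition 3.* Take $C_\gamma=64C$. By adding edges, and vertices if $n<3$, extend the embedded graph to a polygon $G$ of size at most $n$.

Let $W$ be the lattice width of $K$, so that $W\ge64s(n)$. By (F1), a convex subset with at least half the area of $K$ has lattice width at least $W/4$. Bisecting $K$ and applying (F3) to both halves therefore gives two distinct interior lattice points $u,v$.

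The line $uv$ cuts $K$ into two bodies. Let $K'$ be one with at least half the area. Place a boundary edge of $G$ on $uv$ so that $K'$ is a frame with this edge as its only terminal. For any primitive $\xi$, the two slabs cover at most a fraction $32s(n)/W\le1/2$ of $K'$. The remaining area is at least $\operatorname{area}(K)/4\ge F(|G|)$, so the frame is roomy. ∎

### Dissections and layouts

A *dissection* of a piece $H$ cuts it along some interior edges into *parts* of two kinds.

- A *face* is a single triangle, which will be drawn directly.
- A *subpiece* is an admissible piece, which will be drawn recursively. Its terminals are exactly those of its edges that are cut edges or terminals of $H$.

The *skeleton* consists of all edges of faces and all terminals of subpieces.

**Lemma 4.** Every piece $H$, admissible or not, has a dissection into $O(L(|H|)^2)$ parts in which each subpiece has size at most $|H|/2$.

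*Proof.* Choose a centroid triangle $\Delta$ of the dual tree. If $H$ has two terminals, also choose the spine triangle $\Delta'$ nearest to $\Delta$. Make the chosen triangles faces. There are $O(1)$ remaining components, each of size at most $|H|/2$.

Each component has at most two terminals. This is clear when $H$ has one terminal. Otherwise, the two terminals and $\Delta$ (if $\Delta\ne\Delta'$) lie on or behind different sides of $\Delta'$, and the claim follows.

Cut each two-terminal component that is not long into its fewer than $L(|H|)^2$ blocks. A block with at least two spine triangles is a fan. Cut every other block into its spine triangle, which becomes a face, and its hanging piece, if any. ∎

A *layout* of a dissection in a frame $Q$ places the skeleton vertices at lattice points and gives each part $X$ a convex body $Q_X\subseteq Q$, subject to three conditions.

1. The skeleton is a plane straight-line graph that extends the placement of the terminals and otherwise lies in $\operatorname{int}Q$.
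2. The bodies $Q_X$ have pairwise disjoint interiors.
3. For a face $X$, the body $Q_X$ is the positively oriented triangle on its vertices. For a subpiece $X$, it is a frame for $X$.

**Lemma 5.** If every subpiece in a layout has a drawing in its frame, then the whole piece has a drawing in $Q$.

*Proof.* The maps on the parts agree on the cut edges, and their union is injective on the skeleton. A point outside the skeleton belongs to exactly one part $X$ and is mapped into $\operatorname{int}Q_X$. Every skeleton edge lies on the boundary of some $Q_X$, so it misses the interiors of all these bodies. Hence the union is injective. The other requirements are immediate. ∎

We prove Proposition 3 by induction on size. Fix an admissible piece $G$ of size $n\ge1$ and a roomy frame $K$. By Lemma 5, **it suffices to find a layout in which every subpiece is smaller than $G$ and has a roomy frame.** For $n=1$ the construction produces no subpieces, so it also covers the base case.

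## 4. Accounting for area and width

Write $t=t(n)$, $L=L(n)$ and $s=s(n)$. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ depend only on $k$, and never on $C$ or $n$. The notation $o(\cdot)$ refers to $t\to\infty$. Since $t\ge C^\beta$, a large $C$ makes $t$ large for all $n\ge1$ simultaneously.

Let $W$ be the lattice width of $K$, attained by a primitive form $\xi_0$. Roominess gives $W>s$. Put

$$\delta=t^{-1},\qquad \varepsilon=t^{-2k-1},\qquad \tau=6/W,\qquad \eta=t^{5k}/W.$$

Then

$$L^2\varepsilon=O(\delta),\qquad L^2\tau/\varepsilon=o(\eta),\qquad \eta=o(\varepsilon).\tag{1}$$

From now on, distances, disks and squares refer to the metric given by (F2) for $K$. The notation $\operatorname{area}$ keeps its original meaning.

For every $\xi$, a unit disk has $\xi$-width between $\operatorname{wid}_\xi(K)/2$ and $\operatorname{wid}_\xi(K)$. By (F3), every disk of radius $\tau$ therefore has an interior lattice point. Also,

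$$|\xi_0(x)-\xi_0(y)|\le W\|x-y\|\quad\text{for all }x,y.\tag{2}$$

### A measure that ignores the slabs

Let $\lambda=2^{-16/k}$, so that $s(x)\le\lambda s$ for $x\le n/2$. Put

$$s'=\tfrac{1+\lambda}{2}\,s,\qquad K^*=K\setminus S_{\xi_0}(s'),\qquad \mu(Y)=\frac{\operatorname{area}(Y\cap K^*)}{\operatorname{area}(K^*)}.$$

Roominess gives $\operatorname{area}(K^*)\ge F(n)$.

We also have $\operatorname{area}(K^*)=\Omega(\operatorname{area}K)$. If $W\ge32s$, this follows from the upper bound in (F1). Otherwise, take $x\in K\setminus S_{\xi_0}(s)$ and a terminal vertex $v$. Let $I$ be the interval of length $s-s'$ that starts at $\xi_0(x)$ and extends towards $\xi_0(v)$. Then $I\subseteq\xi_0(K)$ and $K\cap\xi_0^{-1}(I)\subseteq K^*$. Since $s-s'=\Omega(W)$, the lower bound in (F1) applies.

Thus $\mu$ is a probability measure on $K$ with density $O(1)$ in our metric. Using (F4), we obtain:

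- A convex subset of $K$ of measure $m>0$ contains a disk of radius $\Omega(m)$.
- In a convex subset of $K$, the points within distance $d$ of its boundary have measure $O(d)$.
- A triangle in $K$ with a side of length $d$ has measure $O(d)$.

Define the *demand* of a subpiece $X$ as $d_X=F(|X|)/F(n)+\varepsilon$. A face has demand $0$.

**Lemma 6.** A frame $Q\subseteq K$ for a subpiece $X$ is roomy in each of the following cases.

(a) $|X|\le n/2$, $\mu(Q)\ge d_X$, and each terminal vertex of $X$ is within distance $\eta$ of a terminal vertex of $G$.

(b) $|X|\le n/L$ and $Q$ contains a disk of radius $t^{-14}$.

*Proof.* (a) First let $\xi=\pm\xi_0$. We have $s(|X|)+W\eta\le\lambda s+t^{5k}\le s'$. By (2), the slabs of $X$ lie in $S_{\xi_0}(s')$, so they have measure $0$.

Any other primitive $\xi$ is linearly independent of $\xi_0$. The determinant of the two forms is a nonzero integer, so

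$$\operatorname{wid}_\xi(K)^2\ge\operatorname{wid}_\xi(K)\,W\ge\operatorname{area}(K)\ge Cn=t^{k^2}\ge s^4.$$

By (F1), the slabs of $X$ have measure $O(1/s)\le\varepsilon$.

In both cases, the part of $Q$ outside the slabs has measure at least $F(|X|)/F(n)$. Its area is therefore at least $F(|X|)$.

(b) For every primitive $\xi$, the disk has $\xi$-width at least $t^{-14}s/2$, whereas $s(|X|)\le L^{-16/k}s\le t^{-16}s$. By (F1), the slabs cover an $O(t^{-2})$ fraction of the disk. The remaining area is $\Omega(t^{-28})\operatorname{area}(K)$, which exceeds $F(n)/L\ge F(|X|)$. ∎

### The budget

Consider a family of $O(L^2)$ parts of a dissection of $G$, whose subpieces all have size at most $n/2$. Summing over these subpieces gives

$$\sum_X F(|X|)\le Cn\bigl(2-(n/2)^{-\beta}\bigr)=F(n)-(2^\beta-1)Cn^{1-\beta}.$$

Now use $F(n)\le2Cn$, the identity $n^{-\beta}=C^\beta\delta$, and (1). Summing over all parts in the family, we get

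$$\sum_X(d_X+2\varepsilon)\le1-\tfrac12(2^\beta-1)C^\beta\delta+O(\delta).\tag{3}$$

Since $C$ is large, **we can meet all these demands and still afford any further loss of measure $O(\delta)$.**

## 5. Cutting and twisting

**Lemma 7 (cutting).** Let $Q\subseteq K$ be a convex body, and let $uv\subseteq\partial Q$ be a segment with distinct lattice endpoints. Suppose $m',m''\ge0$ and $\mu(Q)\ge m'+m''+\varepsilon$. Then there is a lattice point $w$ such that:

- $w$ and the lattice point $\bar w=2w-u$ lie in $\operatorname{int}Q$, within distance $O(\tau/\varepsilon)$ of $u$;
- the line $uw$ cuts $Q$ into convex bodies $Q'\ni v$ and $Q''$ with $\mu(Q')\ge m'$ and $\mu(Q'')\ge m''$.

*Proof.* Rotate a ray about $u$ across $Q$, starting from $uv$. By continuity, we can divide $Q$ into three consecutive sectors of measures $m'$, $\varepsilon$, and at least $m''$.

The middle sector contains a disk of radius $\Omega(\varepsilon)$. Shrink this disk towards $u$ until its radius is $\tau$. The scaling factor is $O(\tau/\varepsilon)<1/2$. Let $w$ be an interior lattice point of the shrunken disk. Both $w$ and $2w-u$ lie in the interior of the middle sector, and the claims follow. ∎

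Suppose $H\subseteq G$ is a piece dissected by Lemma 4. Write $D(H)=\sum_X(d_X+2\varepsilon)$, summed over its parts. The next lemma performs the twist: however long a subpiece is, its exit is placed next to its entrance.

**Lemma 8 (twisting).** Let $e$ be a terminal of $H$. Let $Q\subseteq K$ be a frame for $H$ with $e$ regarded as its only terminal.

(a) Suppose $H$ has one terminal and $\mu(Q)\ge D(H)$. Then the dissection has a layout in $Q$ with $\mu(Q_X)\ge d_X$ for all $X$. Every skeleton vertex lies within distance $\eta/2$ of an endpoint of $e$.

(b) Suppose $H$ has a second terminal $f$, whose position is not prescribed, and $\mu(Q)\ge D(H)+\delta$. Then the same conclusion holds. In addition, there are a convex body $R\subseteq Q$ and an endpoint $a$ of $e$ such that:

- $\mu(R)\ge\delta$, and $\operatorname{int}R$ misses every $Q_X$;
- $f$ lies on $\partial R$, has $R$ on its right, and lies within distance $\eta$ of $a$;
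- $R$ is the intersection of $Q$ with finitely many closed half-planes whose boundary lines pass within distance $\eta$ of $a$.

*Proof.* The parts form a tree, which we root at the part containing $e$. In case (b), attach a dummy leaf across $f$. The *requirement* of a subtree is the sum of $d_X+2\varepsilon$ over its parts, plus $\delta$ if it contains the dummy. An absent subtree has requirement $0$.

We proceed from the root downwards. On reaching a part $X$, we have a convex body $B$ that meets the requirement of its subtree. The entry edge $uv$ of $X$ is already placed on $\partial B$ with the correct orientation. Each application of Lemma 7 below cuts $B$ into $B'\ni v$ and $B''$.

*One-terminal subpiece or dummy.* Give it $B$. The dummy's body is $R$.

*Fan.* Name the endpoints so that $u$ is the pivot. Apply Lemma 7 with $m'=d_X$ and with $m''$ the requirement of the child subtree. Place the other terminal of $X$ on $uw$. Give $B'$ to $X$ and $B''$ to the child subtree.

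*Long piece.* Let $u$ be either endpoint and do the same, but place the other terminal on $w\bar w$. Direct it so that $B'$ is a frame for $X$. The child sees this edge in the reverse direction and has $B''$ on its left.

*Face $uvz$.* If the dummy lies below $X$, name the endpoints so that it lies behind $uz$. Apply Lemma 7 with $m'$ equal to $\varepsilon$ plus the requirement behind $vz$, and $m''$ equal to the requirement behind $uz$. Place $z$ at $w$, and give $B''$ to the subtree behind $uz$.

In this last case, $B'$ lies in the angle $vuw$. Cutting the triangle $uvw$ off $B'$ therefore leaves a convex body with $vw$ on its boundary. Give that body to the subtree behind $vz$. It meets the requirement because the triangle has measure $O(\tau/\varepsilon)\le\varepsilon$.

In every case the new edges lie in $\operatorname{int}B$, apart from the endpoints $u,v$, and do not cross each other. All earlier edges miss $\operatorname{int}B$. So we obtain a layout.

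Each new vertex is within $O(\tau/\varepsilon)$ of an endpoint of the current entry edge. There are $O(L^2)$ steps, so by (1) the accumulated displacement is at most $\eta/2$.

For (b), let $a$ be the vertex $u$ of the first step. On the way to the dummy we always continue into $B''$, whose entry edge has both endpoints within $O(\tau/\varepsilon)$ of the current $u$. Hence all these entry edges, including $f$, lie within $\eta$ of $a$. Each $B''$ is cut out by a line through the current $u$, which gives the description of $R$. ∎

## 6. Pieces with one terminal, and fans

**One terminal.** Dissect $G$ by Lemma 4. By (3), $D(G)\le1=\mu(K)$. Lemma 8(a) gives a layout, and its frames are roomy by Lemma 6(a).

**Fans.** Let $u$ be the pivot, and let the spine triangles be $uv_{i-1}v_i$ for $1\le i\le m$, where $m\ge2$. The vertices $u,v_0,v_m$ are already placed. The body $K$ lies in the angle $v_0uv_m$, which is at most $\pi$.

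Count each spine triangle together with its hanging piece. Choose $j$ so that the total size before triangle $j$, and the total size after it, are both at most $n/2$. Cut along those of $uv_{j-1}$ and $uv_j$ that are not terminals. This gives two or three *groups*.

- A group with at least two spine triangles is a fan $X$ of size at most $n/2$. Make it a subpiece, with requirement $d_X$.
- In any other group, make the spine triangle a face and dissect its hanging piece $H$ by Lemma 4. The group's requirement is $\varepsilon+D(H)$, or just $\varepsilon$ if there is no hanging piece.

By (3), the requirements sum to at most $1-2\varepsilon$. Apply Lemma 7 at $u$ once or twice, each time placing the new spine vertex at $w$. This divides $K$ into consecutive sectors that frame the groups and meet their requirements.

Consider a group with one spine triangle. That triangle has a newly placed vertex within $O(\tau/\varepsilon)$ of $u$, so its measure is at most $\varepsilon$. Cut it off the sector. If there is a hanging piece, lay it out in the convex remainder by Lemma 8(a).

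All skeleton vertices now lie within $\eta$ of $u$, $v_0$ or $v_m$. By Lemma 6(a), all frames of subpieces are roomy.

## 7. Long pieces

Let $G$ be long, with terminals $e_1,e_2$ placed on disjoint segments of $\partial K$. We remove a light stretch of the spine and lay out the two remaining pieces separately. We then draw the stretch in a corridor joining them.

### Step 1: remove a light stretch

Put $\ell=\lceil t^7\rceil$. The piece has at least $L^2\ge2\ell L+2$ blocks. It therefore has $L$ disjoint runs of $2\ell$ consecutive blocks that avoid the first and last blocks. One of these runs, $V$, has size at most $n/L$.

Removing $V$ leaves two vertex-disjoint pieces $H_1,H_2$. The terminals of $H_i$ are $e_i$ and an edge $f_i$ shared with $V$. Dissect both pieces by Lemma 4.

### Step 2: lay out $H_1$ and $H_2$ with a margin

Slide the endpoints of a chord along the two arcs of $\partial K$ from $e_1$ to $e_2$. The measure on the $e_1$ side changes continuously from 0 to 1. By (3), some chord therefore divides $K$ into convex bodies $K_1\supseteq e_1$ and $K_2\supseteq e_2$ with

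$$\mu(K_i)\ge D(H_i)+\kappa\delta.$$

Here $\kappa$ is a sufficiently large constant depending only on $k$.

Let $\varphi_i(x)$ be the distance from $x$ to the complement of $K_i$. Let $h_i(x)$ be the distance from $x$ to the line through $e_i$. Both functions are 1-Lipschitz on the plane. On $K_i$, the first is concave and the second is affine. Hence

$$P_i=\{x\in K_i:\varphi_i(x)\ge\delta h_i(x)\}$$

is convex and contains $e_i$. Since $h_i\le4$ on $K$, we have $\mu(K_i\setminus P_i)=O(\delta)$. The choice of $\kappa$ thus ensures $\mu(P_i)\ge D(H_i)+\delta$.

Apply Lemma 8(b) to $H_i$ in $P_i$, obtaining $R_i$ and $a_i$. By Lemma 6(a), all subpieces of $H_1$ and $H_2$ have roomy frames.

Let $Z$ be the union of the bodies assigned to the parts of $H_1$ and $H_2$. It contains both skeletons and misses $\operatorname{int}R_1$ and $\operatorname{int}R_2$. The two skeletons are disjoint, because the $i$th lies in $e_i\cup\operatorname{int}K_i$.

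### Step 3: find a corridor

Choose $r=\Theta(\delta)$ so that each $R_i$ contains a disk of radius $2r$. Put

$$\sigma=\delta r/4=\Theta(t^{-2}),\qquad \rho=t^{-3}.$$

Tile the plane by a grid of closed squares of side $\rho$, called *cells*. Choose a cell centre $p_i$ such that the disk of radius $r$ about $p_i$ lies in $R_i$.

**Claim.** There is a curve in $K$ from $p_1$ to $p_2$, made of a segment $p_1q_1$, a middle portion, and a segment $q_2p_2$, with these properties.

1. The point $q_i$ lies beyond $p_i$ on the ray from $a_i$ through $p_i$, and $\varphi_i\ge2\sigma$ on $p_iq_i$.
2. The middle portion has distance at least $\sigma$ from $P_1\cup P_2$.
3. The whole curve has distance at least $\sigma$ from $Z\cup\partial K$.

*Proof.* Let
$$\Gamma_i=\{x\in K_i:\varphi_i(x)=2\sigma,\ h_i(x)\ge r\}.$$
Since $\varphi_i(p_i)\ge r>2\sigma$, this is the intersection of a half-plane with the boundary of the convex body $\{\varphi_i\ge2\sigma\}$. It is therefore path-connected.

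Let $q_i$ be the first point beyond $p_i$ on the stated ray with $\varphi_i=2\sigma$. Since $h_i(a_i)=0$, we have $h_i(q_i)\ge h_i(p_i)\ge r$. So $q_i\in\Gamma_i$, and property 1 holds.

Every point of the segment $p_1p_2$ has distance at least $r$ from $\partial K$, so $h_1,h_2\ge r$ on this segment. The segment crosses the dividing chord at a point $z$. Let $z_i$ be the first point from $z$ towards $p_i$ with $\varphi_i=2\sigma$. Then $z_i\in\Gamma_i$. The middle portion follows $\Gamma_1$ from $q_1$ to $z_1$, then the segment $z_1z_2$, then $\Gamma_2$ to $q_2$.

If $h_i(x)\ge r$ and $\varphi_i(x)\le2\sigma$, then $x$ has distance at least $\sigma$ from $P_i$. Indeed, the 2-Lipschitz function $\delta h_i-\varphi_i$ is at least $2\sigma$ at $x$ and at most $0$ on $P_i$. This applies on $\Gamma_i$, and it applies for both values of $i$ on $z_1z_2$. Moreover, points with $\varphi_i\ge2\sigma$ have distance at least $2\sigma$ from $P_{3-i}\cup\partial K$. This proves property 2, and property 3 for the middle portion.

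It remains to separate $p_iq_i$ from the bodies $Q_X\subseteq P_i$. Take one of the half-planes defining $R_i$, and consider the signed distance to its boundary, positive inside. This affine function is at most $\eta<r$ at $a_i$ and at least $r$ at $p_i$. It is therefore at least $r$ along $p_iq_i$.

Consequently the open $\sigma$-neighbourhood $U$ of $p_iq_i$ satisfies $U\cap P_i\subseteq R_i$. If $U$ met a body $Q_X\subseteq P_i$, then $R_i$ would contain a nonempty open subset of $Q_X$, which is impossible. ∎

### Step 4: divide the corridor into convex sections

Since $\|p_i-a_i\|\ge r$, there is a unit vector $\nu_i$ parallel to a cell side with $\langle\nu_i,p_i-a_i\rangle\ge r/\sqrt2$. Put $y_i(x)=\langle\nu_i,x-p_i\rangle$. Then $y_i\ge0$ on $p_iq_i$. Also $y_i\le-r/2$ on $f_i$, because $f_i$ is within $\eta=o(r)$ of $a_i$.

Cells have diameter $o(\sigma)$, so properties 1 and 2 of the Claim imply:

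$$\text{a cell that meets }P_i\text{ and lies in }\{y_i<0\}\text{ misses the curve.}\tag{4}$$

Let $A_i,A_i',A_i''$ be the cells centred at $p_i$, $p_i-\rho\nu_i$ and $p_i-2\rho\nu_i$. They lie within distance $r/2$ of $p_i$.

The cells meeting the curve are connected under side-adjacency. (If the curve passes through a corner, it meets all four cells there.) Choose a simple path of such cells from $A_1$ to $A_2$, and extend it to

$$A_1'',\ A_1',\ A_1,\ \dots,\ A_2,\ A_2',\ A_2''.\tag{5}$$

By (4), these cells are distinct. They lie in $K$ at distance at least $\sigma/2$ from $Z\cup\partial K$. Their number is $O(\rho^{-2})=o(\ell)$.

For each two consecutive cells in (5), call the middle half of their common side a *gate*. The two gates of $A_1'$ lie on opposite sides of that cell. Insert equally spaced translates between them so that there are exactly $\ell-1$ gates in all. Name the gates $J_1,\dots,J_{\ell-1}$ in order, and put $J_0=f_1$ and $J_\ell=f_2$. Define the *sections*

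$$T_j=\operatorname{conv}(J_{j-1}\cup J_j),\qquad 1\le j\le\ell.$$

With $\theta=\rho/\ell=\Theta(t^{-10})$, the following hold.

**(S1)** For $1\le j<\ell$, the segments $J_{j-1}$ and $J_{j+1}$ lie on opposite sides of the line through $J_j$, at distance at least $\theta$ from it.

**(S2)** Nonconsecutive sections, except possibly the pair $T_1,T_\ell$, have distance at least $\theta$.

Property (S1) is immediate from the construction and the bound $y_i\le-r/2$ on $f_i$.

For (S2), first consider the inner sections $T_2,\dots,T_{\ell-1}$. Each is a rectangle or a trapezoid inside one cell. It has distance at least $\rho/(4\sqrt2)$ from every cell other than its own cell and that cell's two neighbours in (5). This handles all nonconsecutive pairs of inner sections except those within $A_1'\cup A_1$. Those pairs are separated by at least $\theta$ in the coordinate $y_1$.

Next, $T_1$ lies in $R_1\cap\{y_1\le-3\rho/2\}$. It is thus covered by cells that meet $P_1$ and lie in this half-plane. By (4), the only such cell in (5) is $A_1''$. Hence $T_1$ has distance at least $\rho/(4\sqrt2)$ from the inner sections outside $A_1'$. It is separated by at least $\theta$ in $y_1$ from the sections in $A_1'$ other than $T_2$. The same argument applies to $T_\ell$. This proves (S2).

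Now we round to the lattice. Move the two trisection points of each gate to lattice points within distance $\tau$. Replace the gate by the segment having these two points as its trisection points. Keep $J_0$ and $J_\ell$ fixed, and redefine the sections accordingly.

The endpoints of a gate move by at most $3\tau$. Signed distances from points of $K$ to its line change by $O(\tau/\rho)=o(\theta)$. So (S1) and (S2) remain true with $\theta/2$ in place of $\theta$, and the inner sections remain in $\operatorname{int}K\setminus Z$.

We still have $J_1\subseteq\operatorname{int}R_1$ and $J_{\ell-1}\subseteq\operatorname{int}R_2$. Therefore

$$T_1\subseteq f_1\cup\operatorname{int}R_1,\qquad T_\ell\subseteq f_2\cup\operatorname{int}R_2,$$

and these two sections are disjoint as well. We conclude:

- Each $T_j$ is a strictly convex quadrilateral with opposite sides $J_{j-1}$ and $J_j$, since each of these segments lies strictly on one side of the other's line.
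- Consecutive sections meet exactly in their common gate, and other pairs are disjoint.
- Apart from $f_1$ and $f_2$, the sections lie in $\operatorname{int}K\setminus Z$.

### Step 5: lay out the light stretch

Label the $2\ell$ blocks of $V$ as in Section 3, so that $f_1=c_0c_1$ and $f_2=c_{2\ell}c_{2\ell+1}$. Let $V_j$ be the union of blocks $2j-1$ and $2j$. Its terminals are the disjoint edges $c_{2j-2}c_{2j-1}$ and $c_{2j}c_{2j+1}$.

For $1\le j<\ell$, place $c_{2j}c_{2j+1}$ on the middle third of $J_j$. Choose its direction so that, as a terminal of $V_j$, it has $T_j$ on its left. By (S1), as a terminal of $V_{j+1}$ it then has $T_{j+1}$ on its left. The orientations at $f_1$ and $f_2$ are correct by Lemma 8(b). Thus $T_j$ is a frame for $V_j$ for every $j$.

The four terminal vertices of $V_j$ now form a strictly convex quadrilateral, in the same cyclic order as on the boundary of $V_j$. The edge $c_{2j-1}c_{2j}$ between the two blocks is a diagonal of this quadrilateral. Cut $T_j$ along the line through that diagonal. This gives each of the two blocks a frame.

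Let $Q$ be the resulting frame of block $i\in\{2j-1,2j\}$. It lies in the angle $c_{i-1}c_ic_{i+1}$. Define its *cap* as the convex part on the far side of the line $c_{i-1}c_{i+1}$ from $c_i$.

The segment $c_{i-1}c_{i+1}$ is a side of the quadrilateral and joins $J_{j-1}$ to $J_j$. At least one of its endpoints is a trisection point of a gate. Take the outer third of that gate next to this endpoint. Together with the other endpoint of the segment, it spans a triangle in the cap. This triangle has base at least $\rho/7$ and height at least $\theta/2$. By (F4), the cap contains a disk of radius $\Omega(\rho\theta)=\Omega(t^{-13})$, and hence one of radius $t^{-14}$.

If block $i$ is a fan, make it a subpiece with frame $Q$. Otherwise its only spine triangle is $c_{i-1}c_ic_{i+1}$. Make that triangle a face, and give the cap to the hanging piece, if there is one. All these subpieces have size at most $|V|\le n/L$, so their frames are roomy by Lemma 6(b).

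Within each section, the skeleton edges are some of the sides and one diagonal of a strictly convex quadrilateral, so they do not cross. By the conclusions of Step 4, the layouts of $H_1$, $V$ and $H_2$ together form a layout of $G$ in $K$. Every subpiece is smaller than $G$ and has a roomy frame.

This completes the last case of the induction, proving Proposition 3 and Theorem 1. ∎

## 8. Concluding remarks

The constant in our proof is very large, and we have not tried to optimise it. The drawings of rooted trees are not upward in general, so the corresponding questions for upward drawings are unaffected.

Some lower bound on the lattice width is necessary in Theorem 1, since complete binary trees need $\Omega(\log n)$ grid lines in each direction. We do not know whether $n^\gamma$ can be replaced by a polylogarithmic function.

## References

1. M. A. Bekos, G. Da Lozzo, F. Frati, G. Liotta, A. Symvonis. Internally-convex drawings of outerplanar graphs in small area. *GD 2025*. arXiv:2508.19913.
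2. T. Biedl. Small drawings of outerplanar graphs, series-parallel graphs, and other planar graphs. *Discrete Comput. Geom.* 45 (2011).
3. P. Bose. On embedding an outer-planar graph in a point set. *Comput. Geom.* 23 (2002).
4. T. M. Chan. Tree drawings revisited. *SoCG 2018*. arXiv:1803.07185.
5. T. M. Chan, Z. Huang. Improved upper and lower bounds for LR drawings of binary trees. arXiv:1912.10148.
6. G. Di Battista, F. Frati. Small area drawings of outerplanar graphs. *Algorithmica* 54 (2009).
7. G. Di Battista, F. Frati. A survey on small-area planar graph drawing. arXiv:1410.1006.
8. F. Frati. Straight-line drawings of outerplanar graphs in $O(dn\log n)$ area. *Comput. Geom.* 45 (2012), 524–533.
9. F. Frati, M. Patrignani, V. Roselli. LR-drawings of ordered rooted binary trees and near-linear area drawings of outerplanar graphs. *SODA 2017*; *J. Comput. Syst. Sci.* (2020). arXiv:1610.02841.
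10. A. Garg, A. Rusu. Area-efficient order-preserving planar straight-line drawings of ordered trees. *Int. J. Comput. Geom. Appl.* 13 (2003).
11. A. Garg, A. Rusu. Straight-line drawings of binary trees with linear area and arbitrary aspect ratio. *J. Graph Algorithms Appl.* 8 (2004), 135–160.
12. P. Gritzmann, B. Mohar, J. Pach, R. Pollack. Embedding a planar triangulation with vertices at specified points. *Amer. Math. Monthly* 98 (1991).
13. C. A. J. Hurkens. Blowing up convex sets in the plane. *Linear Algebra Appl.* 134 (1990), 121–128.
14. F. John. Extremum problems with inequalities as subsidiary conditions. In *Studies and Essays Presented to R. Courant*, 1948.
15. C. E. Leiserson. Area-efficient graph layouts (for VLSI). *FOCS 1980*.
16. L. G. Valiant. Universality considerations in VLSI circuits. *IEEE Trans. Comput.* 30 (1981).
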